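\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}

\begin{document}
\title{Exact Maximum-Flow Oracles for Directed Planar Graphs\\ with Near-Linear Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a directed graph with capacities, a \emph{flow oracle} is a data structure that returns the value of a maximum $st$--flow for any two query vertices $s$ and $t$. We study exact oracles for $n$-vertex planar digraphs with integer capacities at most $C$. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $nC$.

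We give a deterministic oracle with $\Ot(n)$ preprocessing time and $\Ot(\sqrt n)$ query time. We also give an oracle that supports capacity updates and exact queries in $\Ot(n^{2/3})$ worst-case time each, and, for every $q\le\sqrt n$, a static oracle with $\Ot(q)$ query time and $\Ot(n^2/q^2)$ space.

The best previous exact oracle (Karczmarz, SODA~2024) needs more than $n^{5/3}$ preprocessing time to answer queries in sublinear time. Under updates, only approximate answers were available in sublinear time, at $\Ot(n^{6/7})$ per operation. Our oracles use a recursive decomposition into regions with few holes, and summarize each region in a way that does not depend on the amount of flow crossing it.
\end{abstract}

\section{Introduction}

A flow oracle avoids recomputing a maximum flow for every new source and sink. For undirected planar graphs, efficient oracles have long been known. All pairwise flow values are encoded in a tree that can be built in near-linear time~\cite{BSW15}. When the graph changes, exact values can be maintained in $\Ot(n^{2/3})$ time per update and query~\cite{INSW11}.

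Directed planar graphs are harder. A single maximum $st$--flow can be found in $O(n\log n)$ time~\cite{BK09,Eri10}. \L\k{a}cki, Nussbaum, Sankowski, and Wulff-Nilsen~\cite{LNSW12} computed all pairwise values in $\Ot(n^2)$ time. They showed that $\Theta(n^2)$ of these values can be distinct, which rules out a tree of the undirected kind, and they asked for constant query time after subquadratic preprocessing. Nussbaum~\cite{Nus14} asked whether sublinear query time is possible after subquadratic preprocessing.

Karczmarz~\cite{Kar24}, whose work is the closest to ours, answered Nussbaum's question for integer capacities. For a parameter $r\le n$, his exact oracle has preprocessing time and space $\Ot(nr)$ and query time $\Ot(n^{3/2}/r^{3/4})$. With near-linear preprocessing, he can test in $\Ot(n^{3/4})$ time whether the flow value reaches a threshold \emph{fixed in advance}. This yields $(1-\epsilon)$--approximate oracles: a static one with $\Ot(n^{3/4})$ query time, and a dynamic one with $\Ot(n^{6/7})$ time per capacity update and query, for constant $\epsilon$. Filtser, Goranci, Momeni, Patel, and Probst Gutenberg~\cite{FGM26} recently obtained subpolynomial time for approximate queries in dynamic undirected planar graphs. For directed graphs they list the bounds of~\cite{Kar24} as the known ones.

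To our knowledge, two questions remained open. Can \emph{exact} directed queries be answered in sublinear time after near-linear preprocessing? Can they be answered in sublinear time while capacities change, with sublinear time per change?

\subsection*{Contributions}
We answer both questions affirmatively for integer capacities. After $\Ot(n)$ preprocessing, an exact query takes $\Ot(\sqrt n)$ time (Theorem~\ref{thm:static}). Capacity updates and exact queries can be supported in $\Ot(n^{2/3})$ worst-case time each (Theorem~\ref{thm:dynamic}), the same bound as in the undirected case. Both results improve even on the approximate bounds of~\cite{Kar24}.

More space buys faster queries (Theorem~\ref{thm:tradeoff}). In particular, for every $0<\epsilon\le1/2$, query time $\Ot(n^\epsilon)$ is possible in space $\Ot(n^{2-2\epsilon})$. The flow values of $n$ arbitrary pairs can be computed in $\Ot(n^{7/5})$ time, improving on $\Ot(n^{13/7})$~\cite{Kar24}.

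All our algorithms are deterministic. They are weakly polynomial, and our updates change capacities but not the underlying graph. The question of constant query time after subquadratic preprocessing remains open.

\subsection*{Techniques}
We build on the structured recursive decomposition of Klein, Mozes, and Sommer~\cite{KMS13}. By cycling through three balance criteria, it keeps the number of holes constant in every region and contains an $r$--division for every $r$. Having few holes matters here for a specific reason: seen from a region, all that matters about $s$ and $t$ is which holes contain them. So there are only constantly many cases to prepare for.

By planar duality, a flow of value $\lambda$ exists iff the dual has no negative cycle after each length is reduced by $\lambda$ times a winding number~\cite{MN95,Eri10}. As in~\cite{Kar24}, we test this on a compressed graph formed by distances between the boundary vertices of regions. Two obstacles arise.

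First, in a region that separates $s$ from $t$, these distances depend on $\lambda$, because a path may wind around many times. Our main idea is to compute one acyclic maximum flow between the two holes and to use it to define a \emph{height} on a cyclic cover of the region. We show that every subpath of a minimum cut stays in a band of heights containing only 13 copies of each vertex, whatever the graph looks like inside the holes. Distances in this band serve for all $\lambda$ at once. The cover itself appears in Erickson's analysis of planar maximum flow~\cite{Eri10}.

Second, the compressed graph is dense. It is a union of Monge matrices~\cite{FR06,MW10}, and Karczmarz detects negative cycles in it in time $\Ot(N^{3/2})$, where $N$ is its number of vertices. He names $\Ot(N)$ as the target. We reach this bound by replacing each nonnegative Monge matrix with a sparse graph that underestimates it by a factor of at most two. This suffices for one phase of scaling~\cite{Gab85,Gol95}, which we carry out with a near-linear algorithm for general graphs~\cite{BNW22,HJS25,Li25}. The sparse graph is similar in spirit to the approximate distance structures of~\cite{KS98,Tho04}.

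\subsection*{Outline}
Section~\ref{sec:prel} contains definitions and the formal statements of the results. Section~\ref{sec:query} describes the query algorithm and proves it correct. Its two ingredients are the summaries of regions (Section~\ref{sec:summary}) and the negative-cycle algorithm (Section~\ref{sec:monge}). Section~\ref{sec:oracles} derives the three oracles.

\section{Preliminaries}\label{sec:prel}

\subsection{Graph Notation}
The input is a simple planar digraph with $n\ge4$ vertices and integer capacities in $[0,C]$. Arithmetic on $O(\log (nC))$-bit integers takes constant time.

Each edge has two oppositely oriented \emph{darts}, and each dart $d$ has a capacity $c(d)$. Missing arcs get capacity zero. We add edges of capacity zero to obtain a simple plane triangulation. We then replace each vertex by a cycle with one vertex per incident edge, and give the darts of the cycle capacity $\Lambda=6nC+1$. This exceeds the total original capacity. Representing each original vertex by any vertex of its cycle therefore preserves all flow values, and these values are less than $\Lambda$.

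The resulting graph $G=(V,E)$ is cubic and 3-connected. Its dual $H$ is a simple triangulation. The size has grown by a constant factor, so from now on $n=|V|$. The graphs $G$ and $H$ have the same darts, and in $H$ we regard $c$ as a length function. For $S\subseteq V$, let $\delta(S)$ be the set of darts leaving $S$. For a function $g$ on darts and a walk or dart set $W$, let $g(W)$ be the sum of $g$ over $W$.

\subsection{Flows and Duality}
All functions on darts called flows are integral and change sign when a dart is reversed. A \emph{unit $st$--flow} has net outflow $1$ at $s$, $-1$ at $t$, and $0$ elsewhere; it need not respect capacities. The \emph{indicator} of a simple $s$-to-$t$ path ($+1$ on its darts, $-1$ on their reverses) is an example. For a function $\phi$ on dual vertices, let $\nabla\phi(d)=\phi(\head d)-\phi(\tail d)$, with head and tail taken in the dual. The following is standard (see~\cite{MN95,Eri10}) and holds in every connected plane graph.

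\begin{fact}\label{fact:dual}
Let $\pi$ be a unit $st$--flow and let $\lambda^*$ be the maximum $st$--flow value.
\begin{enumerate}
\item[(a)] The circulations are exactly the functions $\nabla\phi$.
\item[(b)] The simple directed dual cycles are exactly the sets $\delta(S)$ for which $S$ and its complement are nonempty and connected. Such a cycle has $\pi$-value $1$ if it is an $st$--cut, and $0$ or $-1$ otherwise.
\item[(c)] Some simple dual cycle $K$ has $\pi(K)=1$ and $c(K)=\lambda^*$.
\item[(d)] If $0\le\lambda\le\lambda^*$, every closed dual walk $W$ has $c(W)-\lambda\pi(W)\ge0$.
\end{enumerate}
\end{fact}

\subsection{Cyclic Covers}\label{sec:cover}
Let $B$ be a connected plane graph with distinct faces $f,g$. Let $\omega$ be the indicator of a simple $f$-to-$g$ path in the dual of $B$. The \emph{cover} of $B$ has vertices $(v,i)$ for $v\in V(B)$ and $i\in\mathbb Z$, where $i$ is called the \emph{sheet}. A dart $d$ from $u$ to $v$ lifts to darts from $(u,i)$ to $(v,i+\omega(d))$, of the same length as $d$.

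Puncture the sphere once in $f$ and once in $g$. The universal cover of the punctured sphere is a plane, and the cover of $B$ is the preimage of $B$ in it. This gives the following.

\begin{fact}\label{fact:cover}
The cover is a plane graph. Each face other than $f$ and $g$ lifts to bounded faces, one for each $i\in\mathbb Z$. In any finite subgraph of the cover, all lifts of vertices of $f$ and $g$ are incident to the unbounded face. If a closed walk $W$ of $B$ is homotopic in the punctured sphere to a simple closed curve, then $|\omega(W)|\le1$.
\end{fact}

\subsection{Clusters and Cluster Trees}
We describe a region of $H$ by its set of faces, which are vertices of $G$.

\begin{definition}
A \emph{cluster} is a nonempty set $X\subseteq V$ that induces a connected subgraph. Its \emph{holes} are the components of $G-X$. Its \emph{boundary size} is $b(X)=|\delta(X)|$, and $\partial X$ is the set of vertices of $H$ incident to darts of $\delta(X)$. The \emph{cost} of a partition into clusters is the sum of their boundary sizes.
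\end{definition}

Let $G_X$ be obtained from $G$ by shrinking each hole to one vertex. Let $H_X$ be the subgraph of $H$ formed by the edges that have an endpoint in $X$ as edges of $G$. The complement of a hole $Y$ is connected, so $\delta(Y)$ is a simple cycle of $H$. Hence $H_X$ is the dual of $G_X$. Its faces are the triangles corresponding to vertices of $X$, and one face for each hole, which we also call a hole. Note that $|\partial X|\le b(X)$.

The next lemma is the decomposition of~\cite{KMS13}, adapted to clusters. Its proof is in the appendix.

\begin{lemma}\label{lem:tree}
In $\Ot(n)$ time one can build a rooted tree $\cT$ of depth $O(\log n)$ whose nodes are clusters with at most nine holes. The root is $V$, the leaves are singletons, and the children of a node partition it. Moreover:
\begin{enumerate}
\item[(a)] Let $v$ belong to a node $X$ of a partition. To \emph{isolate} $v$, repeatedly replace the node containing $v$ by its children until $v$ is a singleton. This increases the cost by $O(\sqrt{|X|})$.
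\item[(b)] For every $1\le r\le n$ there is a partition $\cP_r$ of $V$ into nodes of $\cT$, of cost $O(n/\sqrt r)$, in which every node has $|X|\le r$ and $b(X)=O(\sqrt r)$. It can be listed in $\Ot(n/\sqrt r)$ time.
\end{enumerate}
\end{lemma}

\subsection{Monge Networks}
A matrix $M$ is \emph{Monge} if $M[i,j]+M[i',j']\le M[i,j']+M[i',j]$ whenever $i<i'$ and $j<j'$. Adding a constant to a row or a column preserves this property.

\begin{definition}
A \emph{Monge network} consists of a vertex set and a list of \emph{blocks}. A block has a sequence of row vertices, a sequence of column vertices (repetitions are allowed), and an integer Monge matrix $M$. It contributes an arc of length $M[i,j]$ from its $i$th row vertex to its $j$th column vertex. The \emph{size} of the network is the number of vertices plus the total number of rows and columns.
\end{definition}

All our networks have size and entries polynomial in $nC$, and any entry can be evaluated in $\Ot(1)$ time. We assume this throughout. Section~\ref{sec:monge} proves the following.

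\begin{lemma}\label{lem:negcycle}
One can decide in $\Ot(N)$ time whether a Monge network of size $N$ has a negative cycle.
\end{lemma}

\subsection{Flow Oracles}
Our main results are as follows. Each applies to a planar digraph with integer capacities in $[0,C]$, and each oracle is deterministic and returns the exact maximum $st$--flow value for any distinct $s$ and $t$.

\begin{theorem}\label{thm:static}
There is an oracle with $\Ot(n)$ preprocessing time and space and $\Ot(\sqrt n)$ query time. A query that also specifies temporary capacities in $[0,C]$ for $k\ge1$ arcs takes $\Ot(\sqrt{nk})$ time.
\end{theorem}

\begin{theorem}\label{thm:dynamic}
For every $1\le r\le n$ there is an oracle with $\Ot(n)$ preprocessing time and space that sets the capacity of an arc to any integer in $[0,C]$ in $\Ot(r)$ worst-case time, and answers queries in $\Ot(n/\sqrt r)$ worst-case time. For $r=n^{2/3}$, both bounds are $\Ot(n^{2/3})$.
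\end{theorem}

\begin{theorem}\label{thm:tradeoff}
For every $1\le r\le n$ there is an oracle with $\Ot(n^2/r)$ space, $\Ot(n^3/r^2)$ preprocessing time, and $\Ot(\sqrt r)$ query time.
\end{theorem}

Choosing $r=\min\{n,(n^3/k)^{2/5}\}$ gives the following.

\begin{corollary}
The flow values of any $k\le n^2$ pairs can be computed in $\Ot(n+n^{3/5}k^{4/5})$ time.
\end{corollary}

\subsection{Known Algorithms}\label{sec:known}
We use four deterministic algorithms as subroutines. Here $m$ is the size of the graph in question.
\begin{enumerate}
\item[(A1)] \cite{Mil86} Given a plane triangulation with face weights, none above $2/3$ of the total, one can find in $O(m)$ time a simple cycle of length $O(\sqrt m)$ with at most $2/3$ of the weight on each side.
\item[(A2)] \cite{Kle05,CCE13} A plane digraph with nonnegative lengths and a given face can be preprocessed in $O(m\log m)$ time so that the distance from any vertex of that face to any vertex is reported in $O(\log m)$ time.
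\item[(A3)] In a planar digraph with integer capacities, an integral maximum $st$--flow can be found in $O(m\log m)$ time~\cite{BK09}, and its flow cycles can be cancelled within the same bound~\cite{ST83}.
\item[(A4)] \cite{HJS25}, see also~\cite{Li25}. In any digraph with integer lengths in $[-W,W]$, one can compute the distances from a given source, or report a negative cycle, in $O(m\log^8m\log(mW))$ time.
\end{enumerate}

\section{Computing a Flow Value from Summaries}\label{sec:query}

Let $X$ be a cluster with at most nine holes, and let $(Y,Y')$ be an ordered pair of its holes. If $Y\ne Y'$, let $\pi_X$ be the indicator of a fixed simple $Y$-to-$Y'$ path in $G_X$, and let $\mu_X$ be the maximum flow value from $Y$ to $Y'$ in $G_X$. If $Y=Y'$, let $\pi_X=0$ and $\mu_X=\infty$. The pair of holes will be clear from context.

\begin{definition}
A \emph{summary} of $X$ for $(Y,Y')$ is a Monge network on $\partial X$ in which every row and column carries an integer, its \emph{sheet}. Write $\ell(a)$ for the length of an arc $a$, and $w(a)$ for the sheet of its column minus the sheet of its row. We require:
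\begin{enumerate}
\item[(S1)] For every arc $a$ there is a walk $W$ in $H_X$ from $\tail a$ to $\head a$ with $c(W)=\ell(a)$ and $\pi_X(W)=w(a)$.
\item[(S2)] Let $K$ be a simple directed cycle of $H$ with $c(K)\le\mu_X$. Let $Q$ be a subpath of $K$ that lies in $H_X$ and has distinct endpoints $u,v\in\partial X$. Then some arc $a$ from $u$ to $v$ has $w(a)=\pi_X(Q)$ and $\ell(a)\le c(Q)$.
\end{enumerate}
\end{definition}

To \emph{preprocess} $X$, we list the darts of $\delta(X)$ with the holes they enter. For each of the at most $81$ pairs of holes, we store $\mu_X$, the values of $\pi_X$ on $\delta(X)$, and, if $\mu_X>0$, a summary. Section~\ref{sec:summary} proves the following.

\begin{lemma}\label{lem:summary}
A cluster $X$ with at most nine holes can be preprocessed in $\Ot(|X|)$ time, using only the capacities of edges incident to $X$. Each summary has size $\Ot(b(X))$. With $\Ot(b(X)^2)$ additional time, the result can be stored in $\Ot(b(X)^2)$ space.
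\end{lemma}

The input of Algorithm~\ref{alg:flow} is a partition $\cP$ of $V$ into clusters in which $\{s\}$ and $\{t\}$ are singletons and all non-singleton clusters are preprocessed. A \emph{cut edge} is an edge of $G$ between two different clusters. Let $U$ be the set of endpoints of the cut edges in $H$.

\begin{algorithm}[h]
\DontPrintSemicolon
find a simple path $\Gamma$ from $\{s\}$ to $\{t\}$ in the graph obtained by shrinking each cluster to a vertex\;
on the cut edges, let $\pi$ be the indicator of $\Gamma$\;
\ForEach{$X\in\cP$ with $|X|\ge2$}{
 if $X$ is on $\Gamma$, let $Y$ be the hole from which $\Gamma$ enters $X$ and $Y'$ the hole into which it leaves; otherwise let $Y=Y'$ be any hole\;
 using the data for $(Y,Y')$, find $\psi_X:\partial X\to\mathbb Z$ with $\pi=\pi_X+\nabla\psi_X$ on $\delta(X)$\label{line:psi}\;
}
let $\mu$ be the minimum of $\Lambda$ and all the values $\mu_X$; if $\mu=0$, \Return $0$\;
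for an integer $\lambda$, let $\cN_\lambda$ be the network on $U$ consisting of every dart $d$ of a cut edge, with length $c(d)-\lambda\pi(d)$, and every arc $a$ of the summary of each $X$, with length $\ell(a)-\lambda\bigl(w(a)+\psi_X(\head a)-\psi_X(\tail a)\bigr)$\;
\Return the largest integer $\lambda\in[0,\mu]$ for which $\cN_\lambda$ has no negative cycle, found by binary search\;
\caption{{\sc FlowValue}$(\cP,s,t)$\label{alg:flow}}
\end{algorithm}

\subsection{Consistency of Winding Numbers}
Let $\lambda^*$ be the maximum $st$--flow value. Suppose a non-singleton cluster $X$ is on $\Gamma$. The clusters before it on $\Gamma$ form a connected set that avoids $X$, so $s\in Y$. Similarly $t\in Y'$. If $Y\ne Y'$, every $YY'$--cut of $G_X$ is therefore an $st$--cut of $G$. It follows that $\lambda^*\le\mu$.

\begin{lemma}\label{lem:glue}
The equations in Line~\ref{line:psi} have a solution. For any choice of solutions, extended by zero outside $\partial X$, setting $\pi=\pi_X+\nabla\psi_X$ on each $H_X$ extends $\pi$ to a unit $st$--flow of $G$.
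\end{lemma}
\begin{proof}
Clusters are connected, so $\Gamma$ extends to a simple $s$-to-$t$ path of $G$ with the same cut edges. Let $\pi'$ be its indicator. On $G_X$, the function $\pi'$ is a unit $YY'$--flow if $Y\ne Y'$, and a circulation otherwise. So $\pi'-\pi_X$ is a circulation of $G_X$, and Fact~\ref{fact:dual}(a) provides a solution.

Now take arbitrary solutions. The extension is well defined, because each edge other than a cut edge lies inside exactly one cluster. Both $\pi_X$ and $\nabla\psi_X$ are conserved at every vertex of $X$. At a singleton, all edges are cut edges, where $\pi$ is the indicator of $\Gamma$. Hence $\pi$ is a unit $st$--flow.
\end{proof}

\subsection{Correctness and Running Time}
\begin{lemma}\label{lem:correct}
Let $\mu>0$. For an integer $\lambda\in[0,\mu]$, the network $\cN_\lambda$ has a negative cycle iff $\lambda>\lambda^*$.
\end{lemma}
\begin{proof}
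Extend $\pi$ as in Lemma~\ref{lem:glue}. By (S1), each arc of $\cN_\lambda$ has length $c(W)-\lambda\pi(W)$ for a walk $W$ of $H$ with the same ends. If $\lambda\le\lambda^*$, Fact~\ref{fact:dual}(d) shows that there is no negative cycle.

Let $\lambda>\lambda^*$, and let $K$ be the cycle of Fact~\ref{fact:dual}(c). Then $c(K)=\lambda^*<\mu_X$ for every $X$. A vertex of $H$ outside $U$ is a face of $G$ without cut edges. Thus two edges of $K$ that meet outside $U$ lie inside the same cluster.

Suppose $K$ has at most one vertex in $U$. Then it has no cut edge, and all its edges lie inside one cluster $X$. We get $\pi_X(K)=\pi(K)=1$. So $K$ is a $YY'$--cut of $G_X$ and $c(K)\ge\mu_X$, a contradiction.

We can therefore split $K$, at its vertices in $U$, into paths with distinct endpoints. Each path $Q$ is either a dart of a cut edge or lies inside one cluster $X$. In the latter case, each endpoint of $Q$ is a face of $G$ with a vertex in $X$ and a vertex outside $X$, so it belongs to $\partial X$. By (S2), in either case $\cN_\lambda$ has an arc with the same ends as $Q$ and length at most $c(Q)-\lambda\pi(Q)$. These arcs form a closed walk of length at most $\lambda^*-\lambda<0$.
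\end{proof}

\begin{lemma}\label{lem:query}
If $\cP$ has cost $\beta$, {\sc FlowValue} returns $\lambda^*$ in $\Ot(\beta)$ time.
\end{lemma}
\begin{proof}
Correctness follows from $\lambda^*\le\mu$ and Lemma~\ref{lem:correct}. The shrunken graph is obtained by sorting the stored boundary darts. Line~\ref{line:psi} is a graph search on the $b(X)$ boundary edges of $X$ in $H$. The terms involving $\lambda$ change the matrices of a summary only by row and column constants, and a single dart is a $1\times1$ block. So $\cN_\lambda$ is a Monge network of size $\Ot(\beta)$. We apply Lemma~\ref{lem:negcycle} $O(\log\Lambda)$ times.
\end{proof}

\section{Constructing the Summaries}\label{sec:summary}

\subsection{Distances Between Vertices on Few Faces}
The following lemma is essentially due to Fakcharoenphol and Rao~\cite{FR06} for one face, and to Mozes and Wulff-Nilsen~\cite{MW10} for several. We include a proof of the form we need.

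\begin{lemma}\label{lem:ports}
Let $B$ be a plane graph of size $m$ with a nonnegative integer length on every dart. Let $p$ of its vertices, called \emph{ports}, lie on $O(1)$ given faces. In $\Ot(m)$ time one can build a Monge network on the ports, of size $\Ot(p)$ and with $O(p^2)$ arcs, such that
\begin{itemize}
\item the length of every arc is the length of a walk in $B$ with the same ends, and
\item for distinct ports $u,v$ in the same component, some arc from $u$ to $v$ has length equal to their distance.
\end{itemize}
\end{lemma}
\begin{proof}
We treat each component separately, so assume that $B$ is connected.

\emph{One face.} List the ports of a face in the order of one chosen occurrence of each on its boundary walk. Split the list into halves $u_1,u_2,\dots$ and $\dots,v_2,v_1$. For $i<i'$ and $j<j'$, the ports $u_i,u_{i'},v_{j'},v_j$ occur in this order. Hence a shortest $u_i$-to-$v_{j'}$ path meets a shortest $u_{i'}$-to-$v_j$ path. Exchanging their suffixes shows that the matrix of distances from the $u_i$ to the $v_j$ is Monge. The same holds in the opposite direction. We create these two blocks and recurse on both halves. Each port is in $O(\log p)$ blocks, and entries are evaluated by (A2).

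\emph{Two faces.} Consider an ordered pair $(f,g)$ of distinct given faces. Let $T$ be a shortest-path tree rooted at a vertex $u_0$ of $f$. The edges outside $T$ form a spanning tree of the dual. Let $\gamma$ be its $f$-to-$g$ path, with indicator $\omega$. Let $B_2$ be the subgraph of the corresponding cover induced by sheets $0$ and $1$. By Fact~\ref{fact:cover}, the copies in $B_2$ of the ports of $f$ and $g$ all lie on one face. We apply the one-face construction to them and replace each copy by its original. Walks in $B_2$ project to walks in $B$.

It remains to show that, for ports $u$ on $f$ and $v$ on $g$, some shortest $u$-to-$v$ path lifts to $B_2$. Let $R$ be the path of $T$ from $u_0$ to $v$. Subpaths of $R$ are shortest, so there is a shortest $u$-to-$v$ path $Q$ that follows $R$ from the first time it meets $R$. Extend $R$ inside $f$ and $g$ to the ends of $\gamma$. Since $\gamma$ crosses no edge of $T$, the extended path and $\gamma$ form a simple closed curve. Before reaching $R$, the path $Q$ can cross this curve only on $\gamma$, so its crossings with $\gamma$ alternate in direction. Afterwards it does not cross $\gamma$. The prefix sums of $\omega$ along $Q$ thus take at most two consecutive values, and $Q$ lifts to $B_2$.
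\end{proof}

For $Y=Y'$, we apply Lemma~\ref{lem:ports} to $H_X$ with ports $\partial X$ and set all sheets to zero. This is a summary. In the rest of the section, $Y\ne Y'$.

\subsection{The Flow Across a Short Cycle}
Using (A3), compute an acyclic integral maximum flow $F$ from $Y$ to $Y'$ in $G_X$. Write $\mu=\mu_X$ for its value, and assume $\mu>0$. Being acyclic, $F$ is the sum of the indicators of $\mu$ simple paths. Each of these paths enters and leaves a hole at most once. Therefore
\begin{equation}\label{eq:hole}
|F(R)|\le\mu\qquad\text{for every hole $Y''$ and every subpath $R$ of the cycle $\delta(Y'')$.}
\end{equation}
By Fact~\ref{fact:dual}(a), there is a function $\phi$ on the vertices of $H_X$ with
\begin{equation}\label{eq:phi}
F=\mu\pi_X+\nabla\phi .
\end{equation}

Capacities bound the flow across a dual path from above only. The next lemma shows that a path on a short simple cycle also satisfies a lower bound. This is where the constant number of holes is essential.

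\begin{lemma}\label{lem:band}
Let $K$ be a simple directed cycle of $H$ with $c(K)\le\mu$. Every subpath $Q$ of $K$ that lies in $H_X$ satisfies $-11\mu\le F(Q)\le\mu$.
\end{lemma}
\begin{proof}
Every set $D$ of darts of $K$ in $H_X$ has $F(D)\le c(D)\le\mu$. This gives the upper bound. For the lower bound, it suffices to find such a set $D\supseteq Q$ with $F(D)\ge-10\mu$, since then $F(Q)=F(D)-F(D\setminus Q)\ge-11\mu$.

If $K$ lies in $H_X$, take $D=K$. By~\eqref{eq:phi}, $F(K)=\mu\pi_X(K)\ge-\mu$.

Otherwise, the intersection of the curve $K$ with $H_X$ consists of pairwise disjoint subpaths, which we call \emph{segments}. A segment may be a single vertex. Between consecutive segments, $K$ runs through the interior of a single face of $H_X$. This face is a hole, because all other faces of $H_X$ are faces of $H$. Form a directed multigraph on the holes with one arc per segment, leading from the hole before the segment to the hole after it. The cycle $K$ traces a closed walk through all arcs. So the arc of the segment containing $Q$ lies on a simple directed cycle, possibly a loop.

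We obtain distinct segments $Q_1\supseteq Q,Q_2,\dots,Q_j$ and distinct holes $Y_1,\dots,Y_j$, with $j\le9$, such that the end of $Q_i$ and the start of $Q_{i+1}$ lie on $Y_i$ (indices modulo $j$). Join these two vertices by a subpath $R_i$ of $\delta(Y_i)$, and let $W$ be the closed walk $Q_1R_1\cdots Q_jR_j$ in $H_X$.

Push the interior of each $R_i$ slightly into $Y_i$, without passing over the punctures in $Y$ and $Y'$. The segments are disjoint and the holes are distinct, so the result is a simple closed curve. By Fact~\ref{fact:cover}, $|\pi_X(W)|\le1$, and by~\eqref{eq:phi}, $F(W)\ge-\mu$. Let $D=Q_1\cup\dots\cup Q_j$. By~\eqref{eq:hole},
\[
F(D)=F(W)-\sum_{i=1}^jF(R_i)\ge-\mu-9\mu. \qedhere
\]
\end{proof}

\subsection{The Band}
\begin{proof}[Proof of Lemma~\ref{lem:summary}]
Consider the cover of $H_X$ defined by $\pi_X$. Define the \emph{height} of $(v,i)$ to be $\phi(v)+\mu i$. By~\eqref{eq:phi}, the height increases by $F(d)$ along every lift of a dart $d$. The \emph{band} $B$ is the subgraph induced by the vertices with height in $[-11\mu,2\mu)$. It contains exactly 13 lifts of each vertex, and it can be built from $\phi$ in $\Ot(|X|)$ time. If we normalize $\phi$ to vanish at one vertex, all its sheets are $O(|X|)$ in absolute value, because $|\nabla\phi|\le2\mu$.

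The ports of $B$ are the lifts of vertices of $\partial X$. They lie on $O(1)$ faces of $B$. Indeed, the lifts of vertices of $Y$ and $Y'$ are on the unbounded face. Any other hole lifts to a sequence of faces of the cover, each $\mu$ higher than the previous one. By~\eqref{eq:hole}, the heights on one such face differ by at most $\mu$. So at most 15 of these faces meet the band, and each is contained in a face of $B$.

Apply Lemma~\ref{lem:ports} to $B$ with lengths $c$. Give the row or column of a port $(v,i)$ the vertex $v$ and the sheet $i$. A walk from $(u,i)$ to $(v,j)$ projects to a walk $W$ of the same length with $\pi_X(W)=j-i$. This proves (S1).

For (S2), lift $Q$ so that it starts at a height in $[0,\mu)$. Apply Lemma~\ref{lem:band} to each prefix of $Q$. It shows that the lift stays at heights in $[-11\mu,2\mu)$, and so lies in $B$. The lift joins two distinct ports whose sheets differ by $\pi_X(Q)$. Lemma~\ref{lem:ports} provides an arc between them of length at most $c(Q)$.

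There are $O(b(X))$ ports, so the summary has size $\Ot(b(X))$. It has $O(b(X)^2)$ arcs. To obtain the last space bound, we evaluate and store all their lengths and discard the band and the data structures of (A2).
\end{proof}

\section{A Negative-Cycle Algorithm for Monge Networks}\label{sec:monge}

\subsection{Approximating a Block}
\begin{lemma}\label{lem:sparse}
Let $M$ be a $p\times q$ Monge matrix with integer entries in $[0,W]$, where $W$ is polynomial in $nC$. In $\Ot(p+q)$ time one can build an acyclic digraph with nonnegative integer lengths, a source for each row, and a sink for each column, such that the distance from row $i$ to column $j$ lies between $M[i,j]/2$ and $M[i,j]$.
\end{lemma}
\begin{proof}
Let $i$ be the middle row, and let $j$ be a column minimizing $M[i,j]$. We handle the two quadrants $\{(x,y):x\le i,\ y\ge j\}$ and $\{(x,y):x\ge i,\ y\le j\}$ directly. We recurse on the submatrices $\{x<i,\ y<j\}$ and $\{x>i,\ y>j\}$ if they are nonempty.

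In either quadrant, write
\[
M[x,y]=M[x,j]+\bigl(M[i,y]-M[i,j]\bigr)+D(x,y).
\]
The first two terms are nonnegative, and $D(x,j)=0$. For two columns $y,y'$ of the quadrant with $y'$ farther from $j$,
\[
D(x,y')-D(x,y)=M[x,y']+M[i,y]-M[x,y]-M[i,y']\ge0
\]
by the Monge inequality for rows $x$ and $i$. Thus $0\le D\le W$, and $D(x,y)$ does not decrease as $y$ moves away from $j$.

For each column $y$ of the quadrant, create a new vertex $z_y$ with an arc of length $M[i,y]-M[i,j]$ to column $y$. Link these vertices into a path of zero-length arcs directed towards $z_j$. For each row $x$ of the quadrant and each $k=0,1,\dots,\lceil\log_2(W+1)\rceil$, find by binary search the column $y$ farthest from $j$ with $D(x,y)<2^k$. Add an arc of length $M[x,j]+\lfloor2^{k-1}\rfloor$ from row $x$ to $z_y$.

The shortest route from row $x$ to column $y$ through these new vertices uses the least $k$ with $D(x,y)<2^k$. For this $k$ we have $D(x,y)/2\le\lfloor2^{k-1}\rfloor\le D(x,y)$. So the route has length between $M[x,y]/2$ and $M[x,y]$.

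Every entry lies in some quadrant of the recursion, and every path from row $x$ to column $y$ passes through the vertices of one quadrant containing $(x,y)$. This proves the distance bounds. The recursion has depth $O(\log p)$, and submatrices at the same depth use disjoint rows and columns, which gives the time bound.
\end{proof}

\subsection{Scaling}
\begin{proof}[Proof of Lemma~\ref{lem:negcycle}]
Multiply all lengths $\ell(a)$ by $N+1$. We maintain integer prices $\rho$ on the vertices and a power of two $\epsilon$ such that every arc $a$ satisfies
\[
\ell_\rho(a):=\ell(a)+\rho(\tail a)-\rho(\head a)\ge-\epsilon .
\]
Initially $\rho=0$ and $\epsilon$ is polynomial in $nC$.

While $\epsilon\ge2$, we perform the following phase. In every block, the values $\ell_\rho(a)+\epsilon$ form a nonnegative Monge matrix, to which we apply Lemma~\ref{lem:sparse}. We join each row vertex of the block to the source of its row by an arc of length $-\epsilon/2$. We join the sink of each column to its column vertex by an arc of length zero. The resulting digraph $S$ has size $\Ot(N)$. For each arc $a$, the shortest route between the corresponding row and column vertices through its source and sink has length between
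\[
\frac{\ell_\rho(a)+\epsilon}{2}-\frac\epsilon2=\frac{\ell_\rho(a)}2
\qquad\text{and}\qquad
\ell_\rho(a)+\frac\epsilon2 .
\]
Add a new source with zero-length arcs to all vertices of $S$, and run (A4).

Suppose $S$ has a negative cycle. The graphs of Lemma~\ref{lem:sparse} are acyclic, so this cycle splits at network vertices into routes through single blocks. By the lower bound, the corresponding arcs form a closed walk of negative $\ell_\rho$-length. Prices cancel on closed walks, so we correctly report a negative cycle.

Otherwise, let $\sigma$ be the computed distances. By the upper bound, $\sigma(\head a)\le\sigma(\tail a)+\ell_\rho(a)+\epsilon/2$ for every arc $a$. Hence we may replace $\rho$ by $\rho+\sigma$ and halve $\epsilon$. As $|\sigma|\le N\epsilon/2$, all numbers remain polynomial in $nC$.

After $O(\log(nC))$ phases, $\epsilon=1$. Every simple cycle then has length at least $-N$. Its length is a multiple of $N+1$, so it is nonnegative, and we report that there is no negative cycle.
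\end{proof}

\section{Maintaining the Summaries Efficiently}\label{sec:oracles}

All three oracles start from the tree $\cT$ of Lemma~\ref{lem:tree}. The nodes at one depth are disjoint, so by Lemma~\ref{lem:summary} all non-root nodes can be preprocessed in $\Ot(n)$ total time. By Lemma~\ref{lem:query}, a query only needs a cheap partition into preprocessed clusters and singletons in which $s$ and $t$ are isolated.

\subsection{Static Queries}
\begin{proof}[Proof of Theorem~\ref{thm:static}]
Start from the partition $\{V\}$ and isolate $s$ and $t$. By Lemma~\ref{lem:tree}(a), the cost is $O(\sqrt n)$.

If the query changes $k$ capacities, start from $\cP_r$ with $r=\lceil n/k\rceil$. Isolate $s$, $t$, and both endpoints of every changed edge. No non-singleton cluster is now incident to a changed edge, so all summaries in use are valid. The cost is $O(n/\sqrt r+k\sqrt r)=O(\sqrt{nk})$.
\end{proof}

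\subsection{Capacity Updates}
\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
The tree $\cT$ does not depend on the capacities. We keep the nodes of $\cP_r$ and their descendants preprocessed. A change to an edge affects only those nodes that contain one of its endpoints. There are $O(\log n)$ of them, each with at most $r$ vertices, and we preprocess them again in $\Ot(r)$ time. A query isolates $s$ and $t$ in $\cP_r$. The cost of the resulting partition is $O(n/\sqrt r+\sqrt r)=O(n/\sqrt r)$.
\end{proof}

\subsection{Summaries for Pairs of Regions}
We now summarize the part of the graph outside two regions, as is done for distances in~\cite{Cab12,MS12}. The partition $\cP_r$ may contain many tiny clusters, so we first group them.

\begin{lemma}\label{lem:groups}
In $O(n)$ time, $V$ can be covered by $O(n/r)$ connected, possibly overlapping \emph{groups}, each a union of nodes of $\cP_r$ with total boundary size $O(\sqrt r)$.
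\end{lemma}
\begin{proof}
Give each $X\in\cP_r$ weight $b(X)$, and let $\theta=\Theta(\sqrt r)$ bound these weights. Take a rooted spanning tree of the graph obtained by shrinking the clusters, and process it from the leaves up. A node $X$ receives from each child a \emph{bundle} of weight less than $\theta$, which is either empty or a subtree containing that child.

While the remaining bundles weigh at least $\theta$ in total, remove some of them with total weight in $[\theta,2\theta)$ and output them together with $X$ as a group. Then consider $X$ together with the remaining bundles. If this set weighs at least $\theta$, or $X$ is the root, output it. Otherwise, pass it up as a bundle.

Each group is connected and weighs less than $3\theta$. Each group except the last removes weight at least $\theta$ from further consideration. The total weight is $O(n/\sqrt r)$, so there are $O(n/r)$ groups.
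\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Consider two groups $Z,Z'$, possibly equal. Every component of $G-Z-Z'$ is adjacent to $Z\cup Z'$, and $Z$ and $Z'$ are connected. So each component is a cluster with at most two holes. The boundary sizes of the components sum to $O(\sqrt r)$. By Lemma~\ref{lem:summary}, we can preprocess all of them in $\Ot(n)$ time and store the results in $\Ot(r)$ space. Doing so for all $O(n^2/r^2)$ pairs takes $\Ot(n^3/r^2)$ time and $\Ot(n^2/r)$ space. Both bounds absorb the $\Ot(n)$ needed for the nodes of $\cT$.

For a query, choose groups $Z\ni s$ and $Z'\ni t$. The components of $G-Z-Z'$ and the nodes of $\cP_r$ in $Z\cup Z'$ form a partition of cost $O(\sqrt r)$. Isolating $s$ and $t$ adds $O(\sqrt r)$, and Lemma~\ref{lem:query} applies.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:tree}}
The construction is that of~\cite{KMS13}, except that each side of a separator is broken into connected components. The two-stage argument for part (b) goes back to Frederickson~\cite{Fre87}.

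\begin{proof}
Let $X$ be a node at depth $j$ with $|X|\ge2$. Triangulate each hole of $H_X$ by joining a new vertex to all vertices of the hole. Assign face weights according to $j\bmod3$:
\begin{itemize}
\item[0:] each vertex of $X$, viewed as a face, has weight 1;
\item[1:] each vertex of $X$ has weight equal to the number of darts of $\delta(X)$ leaving it;
\item[2:] one triangle in each hole has weight 1.
\end{itemize}
If the total weight is at most 4, use rule 0 instead. In all cases no face has more than $2/3$ of the weight. Let $J$ be the cycle given by (A1). It divides $X$ into the parts $X_0$ and $X_1$ on its two sides. The children of $X$ are the components of $G[X_0]$ and $G[X_1]$.

\emph{Holes.} Let $X'$ be a component of $G[X_0]$; the other case is symmetric. Let $A$ be the union of $X_1$ and the holes having a triangle on the side of $X_1$. The triangles on that side of $J$ are connected through shared edges, and each hole is connected, so $A$ is connected in $G$. Every other component of $G[X_0]$ is adjacent to $A$ or to a hole lying entirely on the side of $X_0$. Hence the number of holes of $X'$ exceeds the number of holes of $X$ lying entirely on its side by at most one. By induction, nodes at depth $0$, $1$, $2$ modulo 3 have at most $7$, $8$, $9$ holes, respectively. The step from depth $2$ leaves at most $\frac23\cdot9+1=7$ holes, or at most five if rule 0 was substituted.

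\emph{Sizes.} Along every downward path, the size shrinks by a factor of $2/3$ in every three steps. So the depth is $O(\log n)$ and the construction takes $\Ot(n)$ time. The edges between different children of $X$ are edges of $J$. Thus, for a constant $c_0$,
\begin{equation}\label{eq:children}
\sum_{X'\text{ child of }X}b(X')\le b(X)+c_0\sqrt{|X|}.
\end{equation}
If $j\equiv1\pmod 3$, each child also satisfies $b(X')\le\frac23b(X)+c_0\sqrt{|X|}$. Summing~\eqref{eq:children} along a downward path proves (a).

\emph{Part (b).} Starting from $\{V\}$, replace a node by its children as long as $|X|>r$ or $b(X)>36c_0\sqrt r$. We may take $c_0\ge1$, so singletons are never replaced. The result is $\cP_r$.

First perform the replacements of nodes with $|X|>r$. Charge the increase in cost from~\eqref{eq:children} to the vertices of $X$, at $c_0/\sqrt{|X|}$ each. Sizes decrease geometrically, so each vertex is charged $O(1/\sqrt r)$. The cost at this point is $O(n/\sqrt r)$.

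Each remaining replacement, of a node $X$, multiplies its contribution to the cost by at most $1+c_0\sqrt r/b(X)$. Let $X^1,X^2,\dots$ be a downward path of such nodes. One of any three consecutive steps uses the bound for $j\equiv1$, so
\[
b(X^{i+3})\le\tfrac23b(X^i)+3c_0\sqrt r\le\tfrac34b(X^i).
\]
All these boundary sizes exceed $36c_0\sqrt r$. Summing three geometric series gives $\sum_ic_0\sqrt r/b(X^i)\le3\cdot4/36=1/3$. By induction from the leaves, the remaining replacements multiply the cost by at most the largest product of these factors along a path, which is at most $e^{1/3}$. So $\cP_r$ has cost $O(n/\sqrt r)$. It therefore has $O(n/\sqrt r)$ nodes, and a search from the root lists it in $\Ot(n/\sqrt r)$ time.
\end{proof}
\end{document}
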